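\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{definition}{Definition}
\newtheorem{prob}{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_{\rm m}}
\newcommand{\OS}{\mathcal{O}_S}
\newcommand{\Kb}{\overline{K}}
\DeclareMathOperator{\Log}{Log}

\begin{document}
\title[Integral points on covers of tori]
{Integral points on ramified covers of tori\\ over rings of unit rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the conjecture of Lang and Vojta that integral points on a variety of log general type are never Zariski dense.
The basic result is an irreducibility theorem for specializations of a polynomial at $S$-unit points whose coordinates tend to zero at unrelated rates.
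From it we deduce the conjecture for all varieties with a generically finite map to a split torus, over every ring of $S$-integers of unit rank one, such as $\Z[1/p]$ or the integers of a real quadratic field.
This covers the complement of $r+1$ hypersurfaces with normal crossings and total degree at least $r+2$ in $\mathbb P^r$.
It also follows that, for fixed $d\ge2$, only finitely many $d$-th powers are sums of two distinct Fibonacci numbers.
The new ingredient is a way of compensating for a moving field of coefficients, by twisting the cover with its own fibres.
The remaining tools are Siegel's lemma, Faltings' product theorem and known results on $S$-units.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the distribution of integral points on ramified covers of the torus $\Gm^r$.
Throughout, $K$ is a number field, $S$ is a finite set of its places containing the archimedean ones, and $\OS$ is the ring of $S$-integers.
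Absolute values are normalized so that the product formula holds and $h(x)=\sum_w\log^+|x|_w$ is the absolute logarithmic height.

We start from the general equation
\begin{equation}\label{general}
f(x_1,\dots,x_r,y)=0,\qquad x_1,\dots,x_r\in\OS^*,\quad y\in K,
\end{equation}
where $f$ is a polynomial.
If $y$ does not occur, this is a unit equation.
Its solutions are described by Laurent's theorem \cite[Theorem 7.4.7]{BG}: the Zariski closure of any subset of $(\OS^*)^r$ is a finite union of \emph{cosets}, that is, of translates of subtori.
If $r=1$, Siegel's theorem applies.
In the other cases one expects the following (cf.~\cite[Ch.~14]{BG}).

\begin{conj}[Lang, Vojta]\label{LV}
On a smooth variety of log general type and positive dimension over $K,$ no set of $S$-integral points is Zariski dense.
\end{conj}

Consider the complement in $\mathbb P^r$ of a normal crossings divisor of degree at least $r+2$.
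With $r+2$ or more components, the conjecture follows from Laurent's theorem.
With $r+1$ components the complement is a ramified cover of $\Gm^r$, and the conjecture is open already for a conic and two lines, which lead to $y^2=1+x_1+x_2$ (cf.~\cite[Sec.~1.2]{FMZ}).
There are analogous theorems for entire curves \cite{NWY} and over function fields \cite{CZ08,FMZ}.
Over number fields, recent work of Wang and Xiao \cite{WX} proves degeneracy for $r+1$ components through a common point, a situation which normal crossings exclude.

The earlier result closest to ours is due to Corvaja and Zannier \cite[Theorem 1]{CZ05} and rests on the Subspace Theorem.
For $S$-units it reads as follows.

\begin{prop}\label{CZ}
Let $v\in S,$ and let $F$ be a power series with algebraic coefficients converging $v$-adically near $0.$
Let $\tau$ run through a sequence in $(\OS^*)^r$ tending to $0$ at $v,$ with $F(\tau)\in\OS,$ $h(F(\tau))\ll\max_i h(\tau_i)$ and
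\begin{equation}\label{comparable}
\max_i h(\tau_i)\ll-\log\max_i|\tau_i|_v.
\end{equation}
Then the sequence lies in finitely many cosets, on each of which $F$ coincides with a polynomial.
\end{prop}

Condition \eqref{comparable} forces the heights of all coordinates to be comparable, and this is an obstacle even when $\OS^*$ has rank one.
It has been overcome for some special equations with the help of explicit Pad\'e approximations, notably for perfect powers with four digits \cite{CZ13,DNR}.
Our first theorem, on which all the others depend, dispenses with comparability for covers that are unramified above the origin.

\begin{thm}\label{th1}
Let $f\in K[t_1,\dots,t_r,Y]$ be monic in $Y$ and irreducible over $\Kb,$ and assume that $f(0,Y)$ has no multiple root.
Let $v\in S$ and $\varepsilon>0.$
Then the points $\tau\in(\OS^*)^r$ with
\begin{equation}\label{small}
\log|\tau_i|_v\le-\varepsilon\,h(\tau_i)\qquad(i=1,\dots,r)
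\end{equation}
for which $f(\tau,Y)$ is reducible over $K$ lie in finitely many proper cosets.
\end{thm}

\begin{cor}\label{cor1}
Let $a_1,\dots,a_r\ge2$ be multiplicatively independent integers, and let $d\ge2.$
Then $(a_1^{n_1}-1)\cdots(a_r^{n_r}-1)=y^d$ has only finitely many solutions in positive integers $n_1,\dots,n_r,y.$
\end{cor}

For $r=2$ and $n_1=n_2$ see Luca and Walsh \cite{LW}.
Proposition \ref{CZ} applies when all the ratios $n_i/n_j$ are bounded.

For groups of rank one, both \eqref{small} and the condition at the origin can be removed.

\begin{thm}\label{th2}
Let $\Gamma\subset K^*$ be a finitely generated group of rank one.
Let $V$ be a geometrically irreducible variety over $K,$ and $\pi:V\to\Gm^r$ a dominant, generically finite $K$-morphism.
Assume that the points $P\in V(K)$ with $\pi(P)\in\Gamma^r$ are Zariski dense.
Then, over $\Kb,$ the map $\pi$ is a birational map $V\dashrightarrow\Gm^r$ followed by an isogeny.
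\end{thm}

Let $F_n$ denote the $n$-th Fibonacci number.

\begin{cor}\label{cor2}
For each $d\ge2,$ the equation $F_n\pm F_m=y^d$ has only finitely many solutions in integers $n>m\ge0$ and $y.$
\end{cor}

Luca and Patel \cite{LP} solved this equation for $n\equiv m\pmod2$ and left the other case open.
There, finiteness was known under the $abc$ conjecture \cite{KKLL}.

Our last theorem settles Conjecture \ref{LV} for varieties generically finite over a subvariety of a torus, whenever $\OS^*$ has rank at most one.

\begin{thm}\label{th3}
Assume that $|S|\le2.$
Let $V$ be a smooth, geometrically irreducible variety over $K,$ of log general type and positive dimension.
Assume that some $K$-morphism $V\to\Gm^N$ is generically finite onto its image.
Then no set of $S$-integral points on $V$ is Zariski dense.
\end{thm}

\begin{cor}\label{cor3}
Assume that $|S|\le2.$
Let $D_0,\dots,D_r\subset\mathbb P^r$ be hypersurfaces defined over $K$ whose sum is a normal crossings divisor of degree at least $r+2.$
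Then no set of $S$-integral points on its complement is Zariski dense.
\end{cor}

The coordinate hyperplanes show that the bound $r+2$ is sharp.

The difficulty behind Theorem \ref{th1} is the following.
If the coordinates of lower height are substituted into an algebraic power series, there remains a series in the other variables whose coefficients lie in a number field that varies with the point.
The Subspace Theorem does not allow for this.
We make up for the degree of that field with additional algebraic functions, obtained by twisting the cover by its own fibres.

Section \ref{sec-red} reduces Theorem \ref{th1} to a statement on one power series and sorts the coordinates by height.
Section \ref{sec-pre} collects the tools.
Section \ref{sec-bound} contains the approximation argument, which follows the pattern of Roth and of Faltings and W\"ustholz \cite{FW}.
The twists are constructed in Section \ref{sec-th1}, where Theorem \ref{th1} is proved.
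Sections \ref{sec-th2} and \ref{sec-th3} deal with Theorems \ref{th2} and \ref{th3}, and the last section lists what remains open.

\section{Reducing to a weak form}\label{sec-red}

Fix an extension of $|\cdot|_v$ to $\Kb$; convergence always refers to it.
The height of a polynomial is that of the projective point formed by $1$ and its coefficients.
For a multi-index $j$, we write $|j|$ for the sum of its entries.

A sequence of points on an irreducible variety is \emph{generic} if every proper closed subset contains only finitely many of its terms.
As $\Kb$ is countable, every Zariski dense set of algebraic points contains a generic sequence.
For a generic sequence of points $\tau\in(\OS^*)^r$, Northcott's theorem gives $h(\tau_i)\to\infty$, so \eqref{small} implies $\tau\to0$.
Sequences are indexed by $n$, which we usually suppress, and $\ll$, $O$, $o$ refer to $n\to\infty$.

Put $t=(t_1,\dots,t_r)$.
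Consider the following statement.

\medskip\noindent
{\bf (W)} {\it Let $f\in K[t,Y]$ be monic of degree $d$ in $Y,$ and assume that $f(0,Y)$ has $d$ distinct roots in $K.$
Let $y_1,\dots,y_d\in K[[t]]$ be the roots of $f;$ they converge near $0.$
Let $\xi\in K[t,y_1,\dots,y_d].$
If $\xi(\tau)\in K$ along a generic sequence of points $\tau\in(\OS^*)^r$ satisfying \eqref{small}, then $\xi\in K[t].$}

\begin{lem}\label{weak}
Statement {\rm (W)} implies Theorem $\ref{th1}.$
\end{lem}

\begin{proof}
We may enlarge $K$, and adjust $S,v,\varepsilon$, so that $f(0,Y)$ splits.
If the theorem fails, Laurent's theorem yields a generic sequence satisfying \eqref{small} on which $f(\tau,Y)$ is reducible.
On a subsequence, $\prod_{\iota\in I}(Y-y_\iota(\tau))\in K[Y]$ for a fixed nonempty proper subset $I$ of $\{1,\dots,d\}$.
By (W) the coefficients of $\prod_{\iota\in I}(Y-y_\iota)$ lie in $K[t]$, so $f$ is reducible, a contradiction.
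\end{proof}

\begin{definition}
A sequence of pairs $(\theta,H),$ with $\theta\in(\OS^*)^\rho$ and real $H\to\infty,$ is balanced if
\[
H\ll-\log|\theta_l|_v\le h(\theta_l)\ll H\qquad(l=1,\dots,\rho)
\]
and $h(\theta^j)\gg_j H$ for each nonzero $j\in\Z^\rho.$
\end{definition}

\begin{lem}\label{blocks}
Let $\tau$ be a generic sequence in $(\OS^*)^r$ satisfying \eqref{small}.
On a subsequence, the coordinates can be divided into blocks $\tau^{(1)},\dots,\tau^{(k)}$ with the following property.
There are balanced sequences $(\theta_b,H_b),$ $1\le b\le k,$ with $H_b=o(H_{b+1})$ for $b<k,$ such that each $\tau_i$ in the $b$-th block has the form
\[
\tau_i=u_i\,\theta_b^{\,a_i},\qquad h(u_i)=o(H_b),
\]
where $a_i$ is a fixed vector of positive integers.
\end{lem}

\begin{proof}
We may assume that all ratios $h(\tau_i)/h(\tau_j)$ converge in $[0,\infty]$.
Put $\tau_i,\tau_j$ in the same block when the limit is finite and nonzero, and order the blocks by increasing height.

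Fix a block, and let $H$ be the height of one of its members.
Write $\Log x=(\log|x|_w)_{w\in S}$, so that $\|\Log x\|_1=2h(x)$ for $x\in\OS^*$.
We may assume that $H^{-1}\Log\tau_i$ tends to a limit $\lambda_i$ for each $\tau_i$ in the block.
Let $\Lambda$ be the $\Q$-span of the $\lambda_i$, and let $\chi\in\operatorname{Hom}_\Q(\Lambda,\R)$ be minus the $v$-coordinate.
By \eqref{small}, $\chi$ lies in the open cone of functionals that are positive on every $\lambda_i$.
It is therefore the sum of the members of a real basis contained in this cone.
After a small perturbation, the basis is rational and $\chi$ still has positive coordinates in it.

The dual basis $\sigma_1,\dots,\sigma_\rho$ of $\Lambda$ satisfies $\chi(\sigma_l)>0$, and $\lambda_i=\sum_l a_{il}\sigma_l$ with positive rationals $a_{il}$.
Rescaling the $\sigma_l$, we make these integers.
By Dirichlet's theorem there are $S$-units $\theta_l$ with $\Log\theta_l=H\sigma_l+O(1)$.
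As the $\sigma_l$ are linearly independent over $\Q$, the sequence $(\theta,H)$ is balanced.
Finally, $\Log(\tau_i\theta^{-a_i})=o(H)$.
\end{proof}

\section{Preliminaries for Theorem \ref{th1}}\label{sec-pre}

\begin{definition}
A power series $\sum_j\phi_jT^j$ with coefficients in a number field $L$ has size at most $\lambda$ if there are numbers $c_w,R_w\ge1,$ indexed by the places of $L$ and almost all equal to $1,$ such that
\[
|\phi_j|_w\le c_wR_w^{|j|}\quad\text{for all $j$ and $w$},\qquad \sum_w\log R_w\le\lambda.
\]
\end{definition}

This does not depend on the choice of $L$, and no bound is imposed on the $c_w$.
We use two immediate properties.
First, any polynomial over $\Kb$ in $T$ and in series of sizes at most $\lambda_1,\dots,\lambda_q$ has size at most $\lambda_1+\dots+\lambda_q+1$.
Indeed, one multiplies the corresponding $R_w$, with an extra factor $|2|_w$ at the archimedean places.
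Second, if $L\supset K$ has degree $\ell$ over $K$, then
\begin{equation}\label{radius}
|\phi_j|_v\le c\,\exp(\ell\lambda|j|)\quad\text{with $c$ independent of $j$.}
\end{equation}

The next lemma is a form of Eisenstein's theorem.

\begin{lem}\label{eis}
Let $g\in K[T,Y]$ be monic in $Y.$
Let $\eta\in\Kb[[T]]$ satisfy $g(T,\eta)=0,$ where $\eta(0)$ is a simple root of $g(0,Y).$
Then $\eta$ has coefficients in $K(\eta(0))$ and size at most $C(h(g)+1),$ where $C$ depends only on the total degree of $g$ and the number of variables.
\end{lem}

\begin{proof}
The series $z=\eta-\eta(0)$ satisfies an equation $z=\sum c_{j,l}T^jz^l$.
The sum is over boundedly many $(j,l)$ with $2|j|+l\ge2$, and the $c_{j,l}\in K(\eta(0))$ have height $O(h(g)+1)$.
By induction on $|j|$, the coefficient of $T^j$ in $z$ is a polynomial in these numbers, of degree at most $2|j|-1$ and with non-negative integer coefficients.
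Its value at $(1,\dots,1)$ is at most $M^{|j|}$ for a bounded integer $M$, by the complex implicit function theorem.
Take $R_w=\max(1,|M|_w)\max_{j,l}(1,|c_{j,l}|_w)^2$.
\end{proof}

We quote three results.
The first is Siegel's lemma in relative form \cite[Theorem 2.9.19]{BG}.

\begin{prop}\label{siegel}
Let $L/K$ be a finite extension.
Consider $M$ homogeneous linear equations over $L$ in $M'\ge2[L:K]M$ unknowns, each with coefficient vector of height at most $h_0.$
They have a nonzero solution in $K^{M'}$ of projective height at most $h_0+\log M'+O_K(1).$
\end{prop}

The second is Faltings' product theorem \cite{Fa}, in the explicit version of Evertse \cite[Corollary]{Ev95}.

\begin{prop}\label{product}
Let $T_1,\dots,T_B$ be $B\ge2$ blocks of variables, and let $0<\varepsilon_0\le1.$
There is a number $C,$ depending only on $\varepsilon_0$ and the lengths of the blocks, with the following property.
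Let $D_1,\dots,D_B$ be positive integers with $D_b/D_{b+1}\ge C.$
Let $Q\in K[T_1,\dots,T_B]$ be nonzero, of degree at most $D_b$ in $T_b.$
Assume that all derivatives $\partial^\nu Q$ with $\sum_b|\nu_b|/D_b\le\varepsilon_0$ vanish at a $K$-point $(\theta_1,\dots,\theta_B).$
Then, for some $b,$ there is a nonzero $g\in K[T_b]$ with
\[
g(\theta_b)=0,\qquad\deg g\le C,\qquad D_b\,h(g)\le C\,(D_1+\dots+D_B+h(Q)).
\]
\end{prop}

In \cite{Ev95} the point is placed on a proper product subvariety whose factors obey such bounds and are defined over an extension of bounded degree.
One gets $g$ by specializing the Chow form of a proper factor and taking the product of the conjugates.

The third is Evertse's theorem on sums of $S$-units \cite[Theorem 1]{Ev84}.
To obtain the form below, enlarge $S$ so that $\OS$ is principal and clear denominators.

\begin{prop}\label{unit}
The equation $x_1+\dots+x_q=1$ has only finitely many solutions in $(K^*)^q$ which have no vanishing subsum and satisfy
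\[
\sum_{w\notin S}\sum_{i=1}^q\bigl|\log|x_i|_w\bigr|\le\frac1{q+3}\max_i h(x_i).
\]
\end{prop}

\begin{lem}\label{nonzero}
Let $(\theta,H)$ be balanced, and let $g$ run through nonzero polynomials over $K$ of bounded degree with $h(g)=o(H).$
Then $g(\theta)\ne0$ for all large $n.$
\end{lem}

\begin{proof}
Otherwise, on a subsequence, a fixed set of nonzero terms of $g(\theta)$ forms a minimal vanishing subsum.
Dividing by one of them, we get $x_1+\dots+x_q=1$ with $x_i=c_i\theta^{j_i}$, where $j_i\ne0$ and $h(c_i)=o(H)$.
Then $h(x_i)\gg H$, whereas the double sum in Proposition \ref{unit} is $o(H)$.
This contradicts that proposition.
\end{proof}

\section{An upper bound for degrees}\label{sec-bound}

Here $T_b$ and $Z_b$ are blocks of variables of the same length as $\theta_b$, and $\theta_b(1+Z_b)$ is formed coordinatewise.

\begin{lem}\label{main}
Let $\ell,e_1,\dots,e_k$ be fixed positive integers.
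Suppose that for every $n$ we are given a field $L\subset\Kb$ with $[L:K]=\ell,$ and for $b=1,\dots,k$ a pair $(\theta_b,H_b)$ and a series $\Phi_b\in L[[T_b]],$ such that the following hold.
\begin{itemize}
\item[\rm (i)] Each $(\theta_b,H_b)$ is balanced, and $H_b=o(H_{b+1})$ for $b<k.$
\item[\rm (ii)] $\Phi_b$ is integral over $K[T_b],$ has degree $e_b$ over $K(T_b),$ and has size $o(H_b).$
\item[\rm (iii)] The Taylor series $\Phi_b(\theta_b(1+Z_b))$ has coefficients in $K$ and size $O(H_b).$
\end{itemize}
Then $e_1\cdots e_k\le\ell.$
\end{lem}

By (i), (ii) and \eqref{radius}, the point $\theta_b$ lies inside the domain of convergence of $\Phi_b$ for large $n$, so (iii) makes sense.

\begin{proof}
Suppose that $e:=e_1\cdots e_k>\ell$.
Let $\rho$ be the total number of variables, and put $s=|S|$.
Choose $C_0$ with $h(x)\le-C_0\log|x|_v$ for all coordinates $x$ of all the $\theta_b$, for large $n$.
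Fix $\delta>0$ with $(1+\delta)^\rho<e/\ell$, and then an integer $m\ge2$ with
\begin{equation}\label{m}
\Bigl(\frac{e}{\ell(1+\delta)^\rho}\Bigr)^m\ge5,\qquad \frac{4s^3C_0^2}{\delta^2m\rho}\le\frac12.
\end{equation}

For each $n$, choose indices $n=n_1<\dots<n_m$ such that $H_1$ at index $n_{i+1}$ is at least $n$ times $H_k$ at index $n_i$.
Lining up the data belonging to these indices, we get $B=mk$ blocks, again denoted by $(\theta_b,H_b,\Phi_b)$.
They satisfy (i)--(iii) as $n\to\infty$.
The product of their degrees is $e^m$, and all coefficients lie in one field of degree at most $\ell^m$ over $K$.
Let $T$, $Z$, $\theta$ be the concatenations of the blocks; each has $N=m\rho$ entries.
Let $\omega_1,\dots,\omega_N$ be the values of $-\log|\cdot|_v$ at the entries of $\theta$.
For a multi-index $j$, put $\omega(j)=j_1\omega_1+\dots+j_N\omega_N$, and let $j^{(b)}$ be its $b$-th block.

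We introduce a parameter $D$, which tends to infinity with $n$ fixed.
In this proof, $o(D)$ stands for a quantity $X$ with $\lim_{n\to\infty}\limsup_{D\to\infty}|X|/D=0$.
Examples are $O_n(\log D)$, $D/H_b$ and $(D/H_b)\cdot o(H_b)$.
The constants $c,C_1,C_2,\varepsilon_0$ below are independent of $n$ and $D$.

\medskip\noindent{\bf Step 1.} {\it Choice of the monomials.}

For $w\in S\setminus\{v\}$, let $\omega_ia_{w,i}$ be the value of $\log|\cdot|_w$ at the $i$-th entry of $\theta$.
Then $|a_{w,i}|\le C_0$, and $\sum_{w}a_{w,i}=1$ by the product formula.
Let $x$ be uniformly distributed in the simplex $x_i\ge0$, $\sum x_i\le1$ of $\R^N$.
Each $x_i$ has mean $1/(N+1)$, and
\[
\operatorname{Var}\Bigl(\sum_ia_{w,i}x_i\Bigr)
=\frac{(N+1)\sum_ia_{w,i}^2-(\sum_ia_{w,i})^2}{(N+1)^2(N+2)}\le\frac{C_0^2}{N}.
\]
Let $\Omega$ be the convex subset of the simplex on which
\[
\sum_ia_{w,i}\Bigl(x_i-\frac1{N+1}\Bigr)\le\frac{\delta}{2s}\quad\text{for all }w\in S\setminus\{v\}.
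\]
By Chebyshev's inequality and \eqref{m}, $\Omega$ has at least half the volume of the simplex.
Put
\[
J=\{j\in\Z_{\ge0}^N:(j_i\omega_i/D)_i\in\Omega\},\quad
J'=\{j\in\Z_{\ge0}^N:\omega(j)\le(1+\delta)D\}.
\]
Then $J\subset J'$, and $|j^{(b)}|\ll D/H_b$ for $j\in J'$.
Summing over all places of $K$ other than $v$, we have
\begin{equation}\label{J}
\sum_{w\ne v}\max_{j\in J}\log|\theta^j|_w\le\Bigl(1+\frac\delta2\Bigr)D.
\end{equation}
Comparing volumes gives $\lim_{D\to\infty}|J|/|J'|\ge\frac12(1+\delta)^{-N}$.
Hence \eqref{m} shows that $e^m|J|\ge2\ell^m|J'|$ for large $D$.

\medskip\noindent{\bf Step 2.} {\it The auxiliary function.}

Write $\Phi^\kappa=\prod_b\Phi_b^{\kappa_b}$, where $0\le\kappa_b<e_b$.
By (iii), expansion at $\theta_b$ is a homomorphism $K[T_b,\Phi_b]\to K[[Z_b]]$.
It is injective, because it is injective on $K[T_b]$ and $K[T_b,\Phi_b]$ is a domain integral over $K[T_b]$.
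As the blocks $Z_b$ are disjoint, it follows that the $T^j\Phi^\kappa$ are linearly independent over $K$.
Thus the domain $\mathcal R=K[T,\Phi_1,\dots,\Phi_B]$ is a free $K[T]$-module with basis $\{\Phi^\kappa\}$.

We look for a nonzero vector $p=(p_{\kappa,j})$ over $K$ such that
\[
E=\sum_\kappa\sum_{j\in J}p_{\kappa,j}T^j\Phi^\kappa=\sum_jE_jT^j
\]
satisfies $E_j=0$ for all $j\in J'$.
These are $|J'|$ equations in $e^m|J|$ unknowns.
By (ii), each has height at most $\sum_bO(D/H_b)\,o(H_b)+O_n(1)=o(D)$.
Proposition \ref{siegel} provides a solution, which we scale so that one entry equals $1$.
With $\|\cdot\|_w$ the maximum norm,
\begin{equation}\label{p}
\|p\|_w\ge1\ \text{ for all }w,\qquad\sum_w\log\|p\|_w=o(D).
\end{equation}
Note that $E\ne0$.

\medskip\noindent{\bf Step 3.} {\it Vanishing at $\theta.$}

Write $E(\theta(1+Z))=\sum_\nu E^*_\nu Z^\nu$.
By (iii), $E^*_\nu\in K$.
We first estimate this number at $v$, using
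\[
E^*_\nu=\sum_{j\notin J'}E_j\binom j\nu\theta^j.
\]
By (ii), \eqref{radius} and \eqref{p}, there are $\varepsilon_n>0$ tending to $0$ such that $|E_j|_v\le\exp(o(D)+\varepsilon_n\omega(j))$ and $\binom j\nu\le2^{|j|}\le\exp(\varepsilon_n\omega(j))$ for all $j$.
The series $\sum_j\exp(-\varepsilon_n\omega(j))$ converges, and its sum depends only on $n$.
Therefore, uniformly in $\nu$,
\begin{equation}\label{atv}
\log|E^*_\nu|_v\le-(1-3\varepsilon_n)(1+\delta)D+o(D)=-(1+\delta)D+o(D).
\end{equation}

At the other places we use instead
\[
E(\theta(1+Z))=\sum_\kappa\sum_{j\in J}p_{\kappa,j}\,\theta^j(1+Z)^j\,\Phi^\kappa(\theta(1+Z)).
\]
The number of terms and the binomial coefficients contribute $o(D)$, and only at archimedean places.
By (iii), the coefficients of the last factor contribute at most $\sum_b|\nu^{(b)}|\,O(H_b)+O_n(1)$ in total.
With \eqref{J} and \eqref{p} this gives
\begin{equation}\label{notv}
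\sum_{w\ne v}\log|E^*_\nu|_w\le\Bigl(1+\frac\delta2\Bigr)D+C_1\omega(\nu)+o(D).
\end{equation}
Put $c=\delta/(4C_1)$.
For $n$ large, and $D$ large in terms of $n$, the product formula together with \eqref{atv} and \eqref{notv} shows that
\begin{equation}\label{vanish}
E^*_\nu=0\quad\text{whenever }\omega(\nu)\le cD.
\end{equation}

\medskip\noindent{\bf Step 4.} {\it The contradiction.}

Let $Q\in K[T]$ be the determinant of multiplication by $E$ on $\mathcal R$.
It is nonzero, and $Q\in E\mathcal R$ by the Cayley--Hamilton theorem.
By \eqref{vanish}, $\partial^\nu Q(\theta)=0$ whenever $\omega(\nu)\le cD$.

Now $Q$ is a form of degree $e^m$ in the polynomials $\sum_jp_{\kappa,j}T^j$, with coefficients in $K[T]$ that depend only on $n$.
Hence $h(Q)=o(D)$, and for large $D$ the degree of $Q$ in $T_b$ is at most $D_b:=\lceil C_2D/H_b\rceil$.
Since $\omega(\nu)\ll D\sum_b|\nu^{(b)}|/D_b$, the vanishing hypothesis of Proposition \ref{product} holds with a fixed $\varepsilon_0>0$.
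By (i), the ratios $D_b/D_{b+1}$ are as large as we please, and $D_1+\dots+D_B=o(D)$.

Thus, for each large $n$, we find an index $b$ and a nonzero $g\in K[T_b]$ of bounded degree with $g(\theta_b)=0$ and $h(g)=o(H_b)$.
On a subsequence $b$ is constant, and this contradicts Lemma \ref{nonzero}.
\end{proof}

\section{Proof of Theorem \ref{th1}}\label{sec-th1}

By Lemma \ref{weak} it is enough to prove (W).
We use induction on $r$, the case $r=0$ being trivial.

Apply Lemma \ref{blocks}, and split $t=(t^{(1)},\dots,t^{(k)})$ accordingly.
Put
\begin{align*}
P_b&=(\tau^{(1)},\dots,\tau^{(b)},0,\dots,0),\\
\mu_b(T_b)&=\bigl(\tau^{(1)},\dots,\tau^{(b-1)},(u_iT_b^{a_i})_i,0,\dots,0\bigr),
\end{align*}
where $i$ runs through the $b$-th block.
Then $P_0=0$, $P_k=\tau$, $\mu_b(0)=P_{b-1}$ and $\mu_b(\theta_b)=P_b$.
On the polydisc whose radii are the square roots of the absolute values of the entries of $\theta_b$, the map $\mu_b$ tends to $0$ uniformly.
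So for large $n$ the series
\[
\eta_{b,\iota}=y_\iota\circ\mu_b\qquad(\iota=1,\dots,d)
\]
converge there, and $y_1(P_b),\dots,y_d(P_b)$ are distinct roots of $f(P_b,Y)$.
Let $K_0=K$, and let $K_b$ be the splitting field of $f(P_b,Y)$ over $K_{b-1}$.

\begin{lem}\label{eta}
The following hold.
\begin{itemize}
\item[\rm (i)] $\eta_{b,\iota}$ has coefficients in $K_{b-1},$ is integral over $K[T_b],$ and has size $o(H_b).$
\item[\rm (ii)] $\eta_{b,\iota}(\theta_b(1+Z_b))$ has size $O(H_b).$ It is the only power series root of $f(\mu_b(\theta_b(1+Z_b)),Y)\in K[Z_b,Y]$ with constant term $y_\iota(P_b).$
\end{itemize}
\end{lem}

\begin{proof}
The polynomial $f(\mu_b(T_b),Y)$ has bounded degree and height $o(H_b)$.
The polynomial in (ii) has bounded degree and height $O(H_b)$.
Apply Lemma \ref{eis} to each of them.
\end{proof}

The next lemma supplies the functions that make up for the moving fields $K_b$.
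Geometrically, they live on the twist of the cover by its fibre above $P_b$, a device familiar from Hilbert's irreducibility theorem.
The rational point on the twist plays a part similar to that of the anchor in Bombieri's Thue--Siegel principle \cite{Bo}.

\begin{lem}\label{twist}
For each $b<k$ there is $\Phi_b\in K_b[[T_b]]$ which satisfies {\rm (ii)} and {\rm (iii)} of Lemma $\ref{main},$ and whose degree $e_b$ satisfies
\[
[K_b:K_{b-1}]\le e_b\le(d!)^2.
\]
\end{lem}

\begin{proof}
Put $\alpha_\iota=y_\iota(P_{b-1})$, $\beta_\iota=y_\iota(P_b)$ and
\[
\psi_l=\sum_{\iota=1}^d\beta_\iota^{\,l}\,\eta_{b,\iota}\qquad(l=0,\dots,d-1).
\]
By Lemma \ref{eta}\,(ii), an automorphism of $\Kb/K$ permutes the $\beta_\iota$ and the series $\eta_{b,\iota}(\theta_b(1+Z_b))$ in the same way.
So the expansion of $\psi_l$ at $\theta_b$ has coefficients in $K$.

Let $\Phi_b$ be a $K$-linear combination of the $\psi_l$ which generates the field $K(T_b,\psi_0,\dots,\psi_{d-1})$ over $K(T_b)$.
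It is integral over $K[T_b]$.
The two size estimates follow from Lemma \ref{eta}, since constant factors do not affect sizes.
Also $e_b\le(d!)^2$, as $\Phi_b$ lies in the splitting field of $f(P_b,Y)\,f(\mu_b(T_b),Y)$.

Every element of $K[T_b,\psi_0,\dots,\psi_{d-1}]$ is a root of a monic polynomial over $K[T_b]$ of degree at most $e_b$.
Putting $T_b=0$, we see that $K'=K(\psi_0(0),\dots,\psi_{d-1}(0))$ has degree at most $e_b$ over $K$.
It remains to show that $K_b=K_{b-1}K'$.
Let $\gamma\in\operatorname{Gal}(K_b/K_{b-1})$ fix $K'$, and write $\gamma(\beta_\iota)=\beta_{\sigma(\iota)}$.
Since $\psi_l(0)=\sum_\iota\beta_\iota^l\alpha_\iota$, we get
\[
\sum_\iota\beta_{\sigma(\iota)}^{\,l}\,(\alpha_\iota-\alpha_{\sigma(\iota)})=0\qquad(l=0,\dots,d-1).
\]
The $\beta_\iota$ are distinct, so $\alpha_\iota=\alpha_{\sigma(\iota)}$ for all $\iota$.
The $\alpha_\iota$ are distinct too, so $\gamma$ is the identity.
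\end{proof}

Let $g\in K[t,Y]$ be the minimal polynomial of $\xi$; it is monic in $Y$.
Its discriminant $\Delta_g$ does not vanish at $\tau$ for large $n$.

\begin{lem}\label{top}
On a subsequence, $\xi\circ\mu_k$ is a polynomial of bounded degree.
\end{lem}

\begin{proof}
Put $\Phi_k=\xi\circ\mu_k$.
It is a polynomial over $K$ in $T_k$ and the $\eta_{k,\iota}$.
By Lemma \ref{eta}, it has coefficients in $K_{k-1}$, is integral of bounded degree $e_k$ over $K[T_k]$, and obeys both size estimates of Lemma \ref{main}.
Its expansion at $\theta_k$ has coefficients in $K$ by Lemma \ref{eis}, because the constant term $\xi(\tau)$ lies in $K$ and is a simple root of $g(\tau,Y)$.

Pass to a subsequence on which $e_1,\dots,e_k$ and $[K_{k-1}:K]$ are constant.
Lemma \ref{main} with $L=K_{k-1}$, and Lemma \ref{twist}, give
\[
e_1\cdots e_k\le[K_{k-1}:K]\le e_1\cdots e_{k-1}.
\]
Hence $e_k=1$, that is, $\Phi_k\in K[T_k]$.
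Its degree is bounded, as it is a root of the monic polynomial $g(\mu_k(T_k),Y)$.
\end{proof}

We now finish the induction.
Let $M$ bound the degree in Lemma \ref{top}.
Put $\mathcal D=\sum_i|a_i|\,t_i\,\partial/\partial t_i$, summed over the $k$-th block.
Under composition with $\mu_k$, this operator becomes the Euler operator in $T_k$.
So $\xi^*=\mathcal D(\mathcal D-1)\cdots(\mathcal D-M)\xi$ satisfies $\xi^*\circ\mu_k=0$, and in particular $\xi^*(\tau)=0$.
A nonzero algebraic series cannot vanish along a generic sequence, since its minimal polynomial has a nonzero constant term.
Thus $\xi^*=0$, which means that $\xi$ is a finite sum
\[
\xi=\sum_j\xi_j(t')\,(t^{(k)})^j,\qquad t'=(t^{(1)},\dots,t^{(k-1)}).
\]

All partial derivatives of $\xi$ lie in $K[t,\xi,1/\Delta_g]$.
By Taylor's formula in $t^{(k)}$, so do the $\xi_j$.
Therefore $\xi_j(\tau')\in K$ along the generic sequence $\tau'=(\tau^{(1)},\dots,\tau^{(k-1)})$.
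On the other hand, let $\Delta(t')$ be the discriminant of $f(t',0,Y)$.
Differentiating $\xi$ and putting $t^{(k)}=0$, we find that
\[
\Delta^q\,\xi_j\in K[t',y_1(t',0),\dots,y_d(t',0)]
\]
for some $q$.
The induction hypothesis, applied to $f(t',0,Y)$, gives $\xi_j\in K(t')$.
So $\xi$ lies in $K(t)$, and being integral it lies in $K[t]$.
This proves (W) and Theorem \ref{th1}. \qed

\begin{proof}[Proof of Corollary $\ref{cor1}$]
We show by induction on $r\ge1$ that, for any $c\in\Q^*$, the number $c\prod_i(a_i^{n_i}-1)$ is a rational $d$-th power only finitely often.
Fix the $n_i$ modulo $d$, and put $\tau_i=a_i^{-n_i}$.
For a fixed $c'\in\Q^*$, the polynomial $f=Y^d-c'\prod_i(1-t_i)$ then has a rational root at $t=\tau$.
Theorem \ref{th1} applies with $v=\infty$ and $\varepsilon=1$.
So the solutions lie in finitely many sets on which $\tau^j$ is constant for some $j\ne0$.
As the $a_i$ are independent, on such a set $n_i$ is constant whenever $j_i\ne0$.
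This settles the case $r=1$ and gives the inductive step.
\end{proof}

\section{Proof of Theorem \ref{th2}}\label{sec-th2}

Let $\gamma$ generate $\Gamma$ modulo torsion.
Choose $S$ so that $\gamma\in\OS^*$, and $v\in S$ with $|\gamma|_v<1$.
Take a generic sequence of points $P\in V(K)$ with $\pi(P)\in\Gamma^r$.
After passing to a subsequence and translating $\pi$, which does not affect the conclusion, we have
\[
\pi(P)=(\gamma^{m_1},\dots,\gamma^{m_r}),\qquad m=(m_1,\dots,m_r)\in\Z^r.
\]
Let $x=(x_1,\dots,x_r)$ be the coordinates on $\Gm^r$.
Choose a generator $z$ of $K(V)$ over $K(x)$ whose minimal polynomial $f_0(x,Y)$ is monic with coefficients in $K[x]$.
Let $d$ be its degree and $\Delta(x)$ its discriminant.

\begin{lem}\label{chart}
On a subsequence, there is a substitution
\[
x_i=\gamma^{c_i}\prod_{l=1}^rt_l^{\,q_{l,i}}\qquad(i=1,\dots,r),
\]
where $c\in\Z^r$ and the $q_l\in d!\,\Z^r$ are linearly independent, such that the following hold.
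\begin{itemize}
\item[\rm (i)] $\pi(P)=x(\tau)$ for a generic sequence $\tau$ whose coordinates are non-negative powers of $\gamma.$
\item[\rm (ii)] $\Delta(x(t))$ is a Laurent monomial times a polynomial $U(t)$ with $U(0)\ne0.$
\end{itemize}
\end{lem}

\begin{proof}
We may assume that the minimum of $j\cdot m$, over the exponents $j$ occurring in $\Delta$, is attained at a fixed $j_0$.
Then $m$ lies in the rational polyhedral cone defined by the inequalities $(j-j_0)\cdot m\ge0$.
By Carath\'eodory's theorem, this is a finite union of cones spanned by linearly independent vectors of $d!\,\Z^r$.
One of them contains infinitely many terms $m$.
It has $r$ generators $q_1,\dots,q_r$, since by genericity no rational hyperplane contains infinitely many terms.

On a subsequence, $m=c+\sum_l m'_lq_l$ with $c$ fixed and integers $m'_l\ge0$.
Put $\tau_l=\gamma^{m'_l}$.
The sequence $\tau$ is generic because $x(\tau)$ is, and this gives (i).
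For $j\ne j_0$, the integers $(j-j_0)\cdot q_l$ are non-negative and not all zero, and this gives (ii).
\end{proof}

Enlarge $K$ so that the monic irreducible factors of $f_0(x(t),Y)$ over $\Kb(t)$ are defined over $K$.
One of them, say $f_1$, satisfies $f_1(\tau,z(P))=0$ on a subsequence.
Let $W$ be the normalization of $\mathbb A^r$ in the field $K(t)[Y]/(f_1)$.

\begin{lem}
The map $W\to\mathbb A^r$ is \'etale above the origin.
\end{lem}

\begin{proof}
It is \'etale where $t_1\cdots t_rU(t)\ne0$.
The substitution factors through $t\mapsto(t_1^{d!},\dots,t_r^{d!})$, and the ramification indices of a cover of degree at most $d$ divide $d!$.
By Abhyankar's lemma, the map is unramified above the generic point of each divisor $t_l=0$.
By the purity of the branch locus, it is \'etale wherever $U\ne0$ (see \cite[Exp.~X, Sec.~3]{SGA} for both facts).
\end{proof}

We may therefore choose $y\in K[W]$ taking distinct values at the $\deg_Yf_1$ geometric points above the origin.
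Its characteristic polynomial $f\in K[t,Y]$ is monic, and $f(0,Y)$ has no multiple root.
So $y$ generates $K(W)$, and $f$ is irreducible over $\Kb$.
As $y$ is a polynomial in the class of $Y$ with coefficients in $K(t)$, the polynomial $f(\tau,Y)$ has a root in $K$ for all large $n$.
The points $\tau$ satisfy \eqref{small} with $\varepsilon=-\log|\gamma|_v/h(\gamma)$.
By Theorem \ref{th1}, $f$ has degree $1$ in $Y$.

Consequently $\Kb(V)$ embeds over $\Kb(x)$ in $\Kb(t)$, and hence in the field $\Kb(x_1^{1/M},\dots,x_r^{1/M})$ for some $M$.
By Kummer theory, $\Kb(V)$ is generated by the monomials in the $x_i^{1/M}$ that it contains.
Their exponents form a lattice containing $\Z^r$, and a basis of this lattice gives the required birational map. \qed

\begin{proof}[Proof of Corollary $\ref{cor2}$]
Let $\alpha=(1+\sqrt5)/2$, $K=\Q(\alpha)$ and $\Gamma=\alpha^\Z$.
Suppose that a nonzero Laurent polynomial $G$ over $K$ takes values in $\sqrt5\,K^d$ on a Zariski dense subset of $\Gamma^r$, where $K^d$ is the set of $d$-th powers.
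Some geometric component of $\sqrt5\,y^d=G(x)$ then has dense $K$-points above $\Gamma^r$, and so is defined over $K$.
By Theorem \ref{th2} it is unramified over $\Gm^r$ in codimension one.
Hence $G$ is a monomial times a $d$-th power over $\Kb$.

Fix the sign, and fix $e_1=(-1)^n$ and $e_2=(-1)^m$.
Then $\sqrt5(F_n\pm F_m)=G(\alpha^n,\alpha^m)$, where
\[
G=x_1-e_1/x_1\pm(x_2-e_2/x_2).
\]
This $G$ is squarefree and not a monomial.
By the above and Laurent's theorem, the solutions $(n,m)$ lie on finitely many lines.

Suppose that one line carries infinitely many of them.
These include infinitely many pairs $(n_0+pj,m_0+qj)$, where $p\ge q\ge0$, $p>0$ and $(n_0,m_0)$ is a solution.
By the case $r=1$,
\[
G(\alpha^{n_0}x^p,\alpha^{m_0}x^q)=Ax^p+Bx^q+B'x^{-q}+A'x^{-p}
\]
is a monomial times a $d$-th power.
Here $AA'=-e_1$ and $BB'=-e_2$.
If $q=p$, this is a binomial with nonzero coefficients, as $n_0>m_0$.
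If $q=0$, it is $x^{-p}$ times a quadratic in $x^p$ with discriminant $5F_{m_0}^2+4e_1\ne0$.
In both cases it has simple nonzero roots, which is impossible.

Finally, let $0<q<p$.
By \cite[Lemma 2.1]{CZ13}, a polynomial $1+\zeta_1x^{l_1}+\zeta_2x^{l_2}+\zeta_3x^{l_3}$ with $0<l_1<l_2<l_3$ and nonzero $\zeta_i$ is a perfect power only if $\zeta_1\zeta_2/\zeta_3$ equals $-8$ or $9$.
In our case this ratio is $BB'/AA'=\pm1$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{th3}}\label{sec-th3}

Theorem \ref{th2} will leave only varieties birational to a torus.
For these we argue with greatest common divisors, as Corvaja and Zannier \cite{CZ10} did for surfaces, using the following theorem of Levin \cite{Le}.

\begin{prop}\label{levin}
Let $g,g_1\in K[x_1,\dots,x_r]$ be coprime and nonconstant, with $g(0)\ne0.$
For every $\varepsilon>0$ and all $x\in(\OS^*)^r$ outside a proper closed subset depending on $\varepsilon,$
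\[
\sum_w\min\bigl(\log^+|g(x)|_w^{-1},\,\log^+|g_1(x)|_w^{-1}\bigr)\le\varepsilon\max_ih(x_i).
\]
\end{prop}

Suppose that $\Sigma\subset V(K)$ is a Zariski dense set of $S$-integral points.
We may assume that $|S|=2$.
A regular function on $V$ has bounded denominators on $\Sigma$ outside $S$.
So a unit on $V$ takes its values on $\Sigma$ in finitely many classes modulo $\OS^*$.
After shrinking $\Sigma$ and translating, the given morphism sends $\Sigma$ into $(\OS^*)^N$.
By Laurent's theorem, the closure of its image is a coset, which we identify with $\Gm^r$, where $r=\dim V$.

Theorem \ref{th2} with $\Gamma=\OS^*$ now yields a birational map $\varphi:V\dashrightarrow\Gm^r$ whose coordinates have powers that are units on $V$.
As $V$ is normal, $\varphi$ is a morphism.
From here on the rank plays no role, and we enlarge $K$ and $S$ freely.
In particular, we assume that $\varphi$ is defined over $K$ and that $\varphi(\Sigma)\subset(\OS^*)^r$.

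Let $U\subset\Gm^r$ be the largest open set above which $\varphi$ is an isomorphism.
Let $g=\sum_jc_jx^j$ be a Laurent polynomial defining the union $\mathcal Z$ of the components of $\Gm^r\setminus U$ of codimension one; if there are none, put $g=1$.

\begin{lem}\label{rank}
The differences of the exponents occurring in $g$ span $\Q^r.$
\end{lem}

\begin{proof}
Otherwise, in suitable coordinates $\Gm^r=\Gm\times\Gm^{r-1}$, the divisor $\mathcal Z$ is a pull-back from the second factor.
The rest of $\Gm^r\setminus U$ has dimension at most $r-2$.
So $U$ contains $\Gm\times U'$ for a nonempty open set $U'\subset\Gm^{r-1}$.
Then $V$ has a dense open subset of log Kodaira dimension less than $r$.
This is impossible, because the log Kodaira dimension does not decrease on passing to an open subset.
\end{proof}

The image $\varphi(V)$ contains no generic point of $\mathcal Z$.
Indeed, the local ring of such a point is a valuation ring, so it would coincide with the local ring of a preimage, and the point would lie in $U$.
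Hence there is a Laurent polynomial $g_1$, coprime to $g$, which vanishes on $\varphi(V)\cap\mathcal Z$.
By the Nullstellensatz, $(g_1^M/g)\circ\varphi$ is regular on $V$ for some $M\ge1$.

Divide $g$ by its lexicographically least monomial and make a suitable triangular monomial change of coordinates.
Then $g$ becomes a polynomial with $g(0)\ne0$.
Multiplying by a monomial, we make $g_1$ a nonconstant polynomial.
Enlarge $S$ so that the nonzero coefficients of $g$ and $g_1$ are $S$-units and $(g_1^M/g)\circ\varphi$ takes values in $\OS$ on $\Sigma$.

Let $x$ run through a generic sequence in $\varphi(\Sigma)$.
Then $g(x)$ divides $g_1(x)^M$ in $\OS$, so Proposition \ref{levin} gives
\[
\sum_{w\notin S}\bigl|\log|g(x)|_w\bigr|=o\bigl(\max_ih(x_i)\bigr).
\]
Consider the equation $\sum_jc_jx^j/g(x)=1$.
By genericity, it has no vanishing subsum for large $n$.
By Lemma \ref{rank}, the largest height of its terms is $\gg\max_ih(x_i)$, which tends to infinity.
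This contradicts Proposition \ref{unit}. \qed

\begin{proof}[Proof of Corollary $\ref{cor3}$]
The complement is of log general type, since the log canonical divisor is ample.
Let $G_i$ be a form defining $D_i$.
These forms have no common zero, as the divisor has normal crossings.
So the units $G_i^{\deg G_0}/G_0^{\deg G_i}$, $1\le i\le r$, define a finite morphism from the complement to $\Gm^r$, and Theorem \ref{th3} applies.
\end{proof}

\section{Concluding remarks}

None of our results is effective, since Lemma \ref{main} compares several hypothetical solutions of very different heights.
In Corollaries \ref{cor1} and \ref{cor2} the exponent $d$ is fixed, and we do not bound it.

Theorem \ref{th1} holds for every $S$.
The rank one hypothesis enters only through Lemma \ref{chart}, where it guarantees that a monomial of large height is correspondingly small or large at $v$.
In higher rank this fails, as the numbers $2^m/3^n$ near $1$ show at the real place.
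Conjecture \ref{LV} for covers of tori therefore remains open when $|S|\ge3$.
We close with two questions.

\begin{prob}
Decide each of the following.
\begin{itemize}
\item[\rm (i)] Does Theorem $\ref{th2}$ hold for groups $\Gamma$ of rank two?
\item[\rm (ii)] Does {\rm (W)} hold for a single algebraic power series $\xi,$ with no assumption on its conjugates at the origin, if the conclusion is weakened to $\xi\in K(t)$?
\end{itemize}
\end{prob}

\begin{thebibliography}{KKLL}

\bibitem[Bo]{Bo} E. Bombieri, \emph{On the Thue--Siegel--Dyson theorem}, Acta Math. 148 (1982), 255--296.

\bibitem[BG]{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge Univ. Press, 2006.

\bibitem[CZ05]{CZ05} P. Corvaja and U. Zannier, \emph{$S$-unit points on analytic hypersurfaces}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 76--92.

\bibitem[CZ08]{CZ08} P. Corvaja and U. Zannier, \emph{Some cases of Vojta's conjecture on integral points over function fields}, J. Algebraic Geom. 17 (2008), 295--333.

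\bibitem[CZ10]{CZ10} P. Corvaja and U. Zannier, \emph{Integral points, divisibility between values of polynomials and entire curves on surfaces}, Adv. Math. 225 (2010), 1095--1118.

\bibitem[CZ13]{CZ13} P. Corvaja and U. Zannier, \emph{Finiteness of odd perfect powers with four nonzero binary digits}, Ann. Inst. Fourier 63 (2013), 715--731.

\bibitem[DNR]{DNR} Darsana N, P. S. Nair and S. S. Rout, \emph{Perfect powers with few digits and $S$-unit coefficients}, arXiv:2610.08310.

\bibitem[Ev84]{Ev84} J.-H. Evertse, \emph{On sums of $S$-units and linear recurrences}, Compositio Math. 53 (1984), 225--244.

\bibitem[Ev95]{Ev95} J.-H. Evertse, \emph{An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma}, Acta Arith. 73 (1995), 215--248.

\bibitem[Fa]{Fa} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. 133 (1991), 549--576.

\bibitem[FW]{FW} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. 116 (1994), 109--138.

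\bibitem[FMZ]{FMZ} C. Fuchs, V. Mantova and U. Zannier, \emph{On fewnomials, integral points, and a toric version of Bertini's theorem}, J. Amer. Math. Soc. 31 (2018), 107--134.

\bibitem[KKLL]{KKLL} S. Kebli, O. Kihel, J. Larone and F. Luca, \emph{On the nonnegative integer solutions to the equation $F_n\pm F_m=y^a$}, J. Number Theory 220 (2021), 107--127.

\bibitem[Le]{Le} A. Levin, \emph{Greatest common divisors and Vojta's conjecture for blowups of algebraic tori}, Invent. Math. 215 (2019), 493--533.

\bibitem[LP]{LP} F. Luca and V. Patel, \emph{On perfect powers that are sums of two Fibonacci numbers}, J. Number Theory 189 (2018), 90--96.

\bibitem[LW]{LW} F. Luca and P. G. Walsh, \emph{The product of like-indexed terms in binary recurrences}, J. Number Theory 96 (2002), 152--173.

\bibitem[NWY]{NWY} J. Noguchi, J. Winkelmann and K. Yamanoi, \emph{Degeneracy of holomorphic curves into algebraic varieties}, J. Math. Pures Appl. 88 (2007), 293--306.

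\bibitem[SGA]{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental} (SGA 1), Lecture Notes in Math. 224, Springer, 1971.

\bibitem[WX]{WX} J. T.-Y. Wang and Z. Xiao, \emph{Families of unit equations and exponential Diophantine problems via integral points}, arXiv:2604.26497.

\end{thebibliography}
\end{document}
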